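\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\newcommand{\II}{\mathrm{II}}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemme}[theo]{Lemma}

\begin{document}

\title[Stable spheres and neckpinches in positive curvature]{Stable minimal spheres and neckpinches along the Ricci flow in positive sectional curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every $n\geq4$ we construct an open set of metrics of positive sectional curvature on $S^n$ whose Ricci flows create stable minimal spheres and then form a Type I neckpinch. On $S^3$, where positive curvature rules this out, we obtain the same behavior from metrics with positive scalar curvature, almost nonnegative sectional curvature and no stable two-sided minimal surface.
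\end{abstract}

\maketitle

\section*{}

A metric of positive Ricci curvature admits no closed two-sided stable minimal hypersurface. In dimension $3$ the Ricci flow preserves this curvature condition and shrinks the manifold to a round point \cite{H82}. Song \cite{So} showed that positive scalar curvature is not enough. He found a metric on $S^3$ with $R>0$ and no stable minimal sphere whose flow creates such a sphere and runs into a non-trivial singularity, that is, one where the curvature does not blow up everywhere. His argument determines neither the location nor the type of the singularity. This suggests two questions.

\medskip
\textbf{Q1:} How much positivity of the curvature is compatible with these phenomena, in dimension $3$ and above?

\textbf{Q2:} Which singularities can form from such initial data?
\medskip

We say that a flow forms a \emph{Type I neckpinch} at its first singular time $T$ if $|Rm|\leq C/(T-t)$, the curvature stays bounded on a non-empty open set, and the rescalings around any sequence of points with $|Rm|\to\infty$ converge to the round cylinder $S^{n-1}\times\mathbb R$. Our main result is the following (see Sections \ref{high} and \ref{three}).

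\begin{theo}\label{main}
Let $n\geq3$, $N\geq1$ and $\epsilon>0$. There is a non-empty $C^\infty$-open set of metrics $g$ on $S^n$ such that
\begin{enumerate}
\item if $n\geq4$, then $g$ has positive sectional curvature; if $n=3$, then $R>0$ and $\sec>-\epsilon\min(R,\diam^{-2})$,
\item $(S^n,g)$ contains no closed two-sided stable immersed minimal hypersurface,
\item at some time before the first singularity, the Ricci flow starting at $g$ contains $N$ disjoint stable embedded minimal $(n-1)$-spheres,
\item the first singularity is a Type I neckpinch.
\end{enumerate}
\end{theo}

For $n=3$ one cannot take $\epsilon=0$, since metrics on $S^3$ with $\Ric\geq0$ immediately acquire $\Ric>0$ \cite{H86}. For $n\geq4$ one cannot ask for a positive curvature operator \cite{BW} or for strict $1/4$-pinching \cite{BS}. The other type of singularity also occurs (see Section \ref{two}).

\begin{theo}\label{typeII}
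For every $\epsilon>0$ there is a metric on $S^3$ satisfying (1) and (2) whose first singularity is of Type II.
\end{theo}

It was known that the flow can destroy $\sec>0$ in higher dimensions \cite{BW07,GZ}, and Bettiol and Krishnan \cite{BK} proved this on $S^4$. On homogeneous spheres the condition is preserved \cite{DGZ}. Neckpinches were constructed by Angenent and Knopf \cite{AK}, and with Berger cross-sections by Isenberg, Knopf and \v Se\v sum \cite{IKS}, from metrics that already contain a neck. To our knowledge, no positively curved metric on a sphere was known to form a neckpinch.

For $n\geq4$ we use a long convex hypersurface in a Cheeger deformation \cite{Ch} of Euclidean space. The point is that the set of Berger spheres that survive until a given time is not convex in the natural parameters. For $n=3$ we rely on Song's observation, related to \cite{LS}, that a non-constant warping factor slows down the shrinking of a tube. We use it with tiny amplitude and high frequency, in the manner of Nash's corrugations. We do not decide whether a non-trivial singularity can form on $S^3$ with no stable sphere at any earlier time.

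Section \ref{prelim} collects the tools, including a criterion for neckpinching in all dimensions. Sections \ref{high} and \ref{three} prove Theorem \ref{main} for $n\geq4$ and for $n=3$. Section \ref{two} proves Theorem \ref{typeII}.

\section{Preliminaries}\label{prelim}

We write $m=n-1$ and $\Box=\partial_t-\Delta$, acting on tensors in Uhlenbeck's moving frames. A point is an \emph{$\epsilon$-neck point} if, after scaling so that $R=1$ there, it is the center of a region $\epsilon$-close in $C^{[1/\epsilon]}$ to $S^m\times(-1/\epsilon,1/\epsilon)$ with the standard metric. A complete connected manifold consisting of $\epsilon$-neck points, with $\epsilon$ small, is an $S^m$-bundle over $\mathbb R$ or $S^1$.

\subsection{Local control of the flow}

\begin{lemme}\label{conv}
Let $(M_i,g_i(t))$, $t\in[0,t_i]$, be closed Ricci flows with $t_i\to t_\infty$. Suppose that $(M_i,g_i(0),x_i)$ converges smoothly to $(\Sigma,k)\times\mathbb R^j$, where $\Sigma$ is closed and the flow of $k$ is smooth on $[0,t_\infty]$. Then the pointed flows converge smoothly to the product flow, uniformly on $[0,t_i]$.
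\end{lemme}

\begin{proof}
Pseudolocality \cite[Theorem 10.3]{P} bounds the curvature at any fixed distance from $x_i$, for large $i$. The bound, and the time for which it holds, depend only on the geometry of the limit. By Shi's estimates the flows subconverge on this time interval to a complete flow of bounded curvature, which is the product flow by uniqueness \cite{CZ}. Finitely many repetitions cover $[0,t_i]$.
\end{proof}

\begin{lemme}\label{local}
Let $g(t)$, $t\in[t_0,t']\subset[0,S)$, be a closed Ricci flow, with $S\leq1\leq A$. Let $V$ be a compact domain such that $|Rm|\leq A/(S-t)$ within distance $\sqrt{S-t}/A$ of $V$. Let $u\leq1$ be continuous on $V\times[t_0,t']$, with $u(\cdot,t_0)\leq0$ and
$$\Box u\leq A(S-t)^{-1/2}|\nabla u|$$
in the barrier sense where $u>0$. Then $u(x,t)\leq C(n,A)\,e^{-d_{t_0}(x,\partial V)}$.
\end{lemme}

\begin{proof}
Put $d=d_t(x,\cdot)$. By \cite[Lemma 8.3]{P}, $\Box d\geq-C(S-t)^{-1/2}$ in the barrier sense where $d\geq1$, and
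\begin{equation}\label{distortion}
d_t(x,y)\geq d_{t_0}(x,y)-C\qquad(x,y\in V).
\end{equation}
Let $\varphi$ be smooth and nondecreasing, equal to $1$ on $[0,1]$ and to $e^r$ for large $r$. For $C'$ large,
$$C'e^{-d_{t_0}(x,\partial V)}\exp\Big(C'\int_{t_0}^t(S-s)^{-1/2}ds\Big)\varphi(d)$$
is a strict supersolution exceeding $1$ on $\partial V$. It therefore dominates $u$.
\end{proof}

\begin{lemme}\label{cap}
Let $g(t)$, $t\in[0,T)$, be a closed connected Ricci flow with $T<\infty$. Let $\Omega$ be a compact domain with non-empty boundary, near which the curvature stays bounded. If the curvature operator is at least $c>0$ on $\Omega\times\{0\}$ and on $\partial\Omega\times[0,T)$, then the curvature stays bounded on $\Omega$.
\end{lemme}

\begin{proof}
Every compact set of positive curvature operators lies in a closed convex $O(n)$-invariant set, preserved by Hamilton's ODE, whose elements are asymptotically of constant curvature as their norm tends to infinity \cite{H86,BW,BS}. By the maximum principle, $Rm$ stays in such a set on $\Omega$. If it were unbounded, we could rescale at points of maximal curvature in $\Omega$, using Perelman's noncollapsing theorem. The boundary would move off to infinity, while the limit would have constant positive curvature and so be compact. This is impossible.
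\end{proof}

\begin{lemme}\label{cmc}
Suppose that a tube is, near each point and after scaling, sufficiently close to a product $(S^m,k)\times\mathbb R$, with $k$ in a fixed compact family. Then it is foliated by constant mean curvature spheres close to the product slices. If some leaf lies between two leaves of larger volume, then one of the leaves between these two is minimal and stable.
\end{lemme}

\begin{proof}
The foliation is given by the implicit function theorem, as in \cite{H97}. At an interior minimum of the volume of the leaves we have $H=0$ and $H'\geq0$. The lapse $\phi>0$ then satisfies $-\Delta\phi-(|\II|^2+\Ric(\nu,\nu))\phi=H'\geq0$, which implies stability.
\end{proof}

\subsection{A criterion for neckpinching}

The next lemma is a local form of the pinching estimates of Hamilton--Ivey, \cite{H97} and \cite{Br18}. We give a direct proof valid for all $n\geq3$.

\begin{lemme}\label{liouville}
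There is $\epsilon_0=\epsilon_0(n)>0$ such that a complete noncompact ancient flow consisting of $2\epsilon_0$-neck points at all times is a shrinking round cylinder.
\end{lemme}

\begin{proof}
Let $\lambda$ be the smallest Ricci eigenvalue, which is simple. Let $e$ be a unit eigenvector and put $\mu=(R-\lambda)/m$. Write $Rm=Rm'+F$, where $Rm'$ is the average of $Rm$ over $O(e^\perp)$. Then $|\lambda|+|F|\leq C\epsilon_0R$. From $\Box\Ric_{ij}=2R_{ikjl}\Ric_{kl}$ we get
$$\Box R=2\lambda^2+2m\mu^2+O(|F|^2),\qquad \Box\lambda\geq2\mu\lambda-C|F|^2+cR|\nabla e|^2 .$$

The tensor $Rm'$ is a combination of the Kulkarni--Nomizu products $g\wedge g$ and $(e\otimes e)\wedge g$. The tensor $F$ is orthogonal to $g\wedge g$ and to $(e\otimes v+v\otimes e)\wedge g$ for every $v$. Hence $|\langle F,\Box Rm'\rangle|\leq CR|F||\nabla e|^2$.

Next, $\Box Rm=Q(Rm)$, where $Q_{ijkl}=R_{ijpq}R_{klpq}+2R_{ipkq}R_{jplq}-2R_{iplq}R_{jpkq}$, and $Q(Rm')\perp F$. With indices $a,b,c,d$ in $e^\perp$, the tensor $F$ has four orthogonal components: the Weyl part of $R_{abcd}$, its traceless Ricci part, the traceless part of $R_{aebe}$, and the trace-free tensor $R_{abce}$. The linearization of $Q$ at the unit cylinder multiplies them by $0$, $2(m-2)$, $-2$ and $0$ respectively. (The last value comes from the first Bianchi identity.) All four are less than $2(m-1)$, which is the value of $2R/m$ on the unit cylinder. So
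$$\langle F,\Box F\rangle\leq(\tfrac2m-c)R|F|^2+CR|F||\nabla e|^2 .$$

With $\mathcal L=\Box-2\nabla\log R\cdot\nabla$, these relations give
$$\mathcal L\frac\lambda R\geq c\frac{\lambda^2}R-C\frac{|F|^2}R+c|\nabla e|^2,\qquad
\mathcal L\frac{|F|^2}{R^2}\leq-c\frac{|F|^2}R+C\epsilon_0|\nabla e|^2 .$$
Choose $A$ large and then $\epsilon_0$ small. Then $u=\lambda/R-A|F|^2/R^2$ satisfies $\mathcal Lu\geq cRu^2$.

Suppose that $\inf u<0$, and rescale around space-time points approaching the infimum. The neck condition gives a smooth limit on a backward parabolic neighborhood, at whose center $u$ attains a negative minimum. This contradicts the inequality. So $u\geq0$, and in particular $\Ric\geq0$. The manifold has two ends, so it splits off a line by the Cheeger--Gromoll theorem. Thus $\lambda=0$, and then $F=0$. The cross-section is round by Schur's lemma if $m\geq3$. If $m=2$ it is a noncollapsed ancient flow on $S^2$, which is round by \cite[11.3]{P}.
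\end{proof}

We take $\epsilon_0$ so small that at $\epsilon_0$-neck points
\begin{equation}\label{neck}
|\nabla R^{-1/2}|\leq1,\qquad -\tfrac3m\leq\partial_tR^{-1}\leq-\tfrac3{2m}.
\end{equation}

\begin{prop}\label{criterion}
There is $\epsilon_1=\epsilon_1(n)>0$ with the following property. Let $g(t)$, $t\in[s,T)$, be a maximal Ricci flow on $S^n$, and let $U$ be a non-empty compact set of $\epsilon_1$-neck points at time $s$. Put $\Theta=m/(2R(\cdot,s))$ and $\rho=\min_U\Theta$, and assume $\Theta\geq3\rho$ on $\partial U$. Then $T\leq s+2\rho$, and on $U\times[s,T)$:
\begin{enumerate}
\item every point is an $\epsilon_0$-neck point, and $R\leq m/(T-t)$,
\item $R(x,t)\leq4R(x,s)$ whenever $\Theta(x)\geq3\rho$,
\item the rescalings around any sequence with $R\to\infty$ converge to the cylinder.
\end{enumerate}
\end{prop}

\begin{proof}
Normalize $s=0$ and $\rho=1$. Item (2) holds for $t<\min(T,2)$ by Lemma \ref{conv}. We claim that $U$ consists of $\epsilon_0$-neck points at these times.

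If not, there are flows with $\epsilon_1\to0$, times $t_i<2$ and points $x_i\in U_i$ such that $U_i\times[0,t_i]$ consists of $\epsilon_0$-neck points, while $(x_i,t_i)$ is not an $\epsilon_0/2$-neck point. Lemma \ref{conv} forces $\liminf t_i/\Theta(x_i)\geq1$. Since $R(x_i,\cdot)$ is increasing, the same lemma gives $R(x_i,t_i)\to\infty$.

Rescale by this number and shift $t_i$ to $0$. By (\ref{neck}) we have $R\leq m/|t|$ on $U_i$. By (\ref{neck}) and (2), the distance from $x_i$ to $\partial U_i$ tends to infinity at each time. (This boundary is non-empty, because $S^n$ is not covered by necks.) We obtain a complete noncompact limit on $(-\infty,0)$, which is a cylinder by Lemma \ref{liouville}. By (\ref{neck}) its scalar curvature tends to $1$ as $t\to0$, and the curvature of the rescaled flows stays bounded on any fixed ball up to time $0$. So the convergence extends to time $0$, a contradiction.

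Integrating (\ref{neck}) now gives $T\leq4/3$ and the rest of (1). The same blow-up argument proves (3).
\end{proof}

\section{Positive sectional curvature in dimension at least four}\label{high}

\subsection{The extinction time of Berger spheres}

For a metric $k$ with positive curvature operator, let $T(k)$ be the time at which its flow shrinks to a round point \cite{H86,BW}. This time is continuous in $k$, and the convergence is uniform on compact families.

Divide $S^3(r)\times S^1(\xi)$ by the diagonal circle action. The quotient is the unit sphere with its metric multiplied by $a=r^2\xi^2/(r^2+\xi^2)$ along the Hopf fibers and by $b=r^2$ across them. Its flow is
$$\dot a=-4a^2/b^2,\qquad\dot b=-8+4a/b .$$
With $u=\sqrt{1-a/b}$ we have $\dot u=-4u(1-u^2)/b$, and $b(1-u^2)/u$ is constant. The extinction time is therefore $\frac b8\big(1+\frac{1-u^2}u\operatorname{artanh}u\big)$, that is,
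$$T_B(r,\xi)=\frac18\Big(r^2+\frac{r\xi^2}{\sqrt{r^2+\xi^2}}\operatorname{arsinh}\frac r\xi\Big).$$
This function has positive derivative in $r$. Along the flow, $R\geq6/b\geq3/(4(T_B-t))$.

Define the smooth function $G_0$ by $T_B(G_0(\xi),\xi)=1/8$. Then $G_0<1$, and $G_0=1-o(\xi)$ as $\xi\to0$. So $G_0$ is not convex near $0$. There is thus a compact interval $\hat J\subset(0,\infty)$ on which
$$G_0''<0,\qquad 1/2<G_0<1 .$$

Fix a compact interval $J$ in the interior of $\hat J$, and disjoint compact intervals $J_1,\dots,J_N$ in the interior of $J$. Take nonzero bump functions $b_j\geq0$ supported in $J_j$, so small that
$$G=G_0-\sum s_jb_j$$
satisfies $G''<0$ and $G>1/2$ for all $s_j\in[0,1]$. Choose $\gamma>0$ with $\min_{J_j}T_B(G_0-b_j,\xi)<1/8-3\gamma$ for each $j$, and set $T_0=1/8-2\gamma$. The numbers $s_j$ are fixed later; until then all estimates are uniform in them.

\subsection{Construction of the metrics}

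Consider the flat metric
$$|dw|^2+\ell^2|dy|^2+L^2d\xi^2+\xi^2d\alpha^2,\qquad (w,y,\xi,\alpha)\in\mathbb C^2\times\mathbb R^{n-4}\times(0,\infty)\times S^1 .$$
Let $W\cong\mathbb C^2\times\mathbb R^{n-4}\times(0,\infty)$ be its quotient by the free circle action rotating $w$ and $\alpha$. We describe a vector in $W$ by the components of its horizontal lift, so that $\langle iw,dw\rangle+\xi^2d\alpha=0$. Put $r=|w|$.

By O'Neill's formula $W$ has $\sec\geq0$. Its curvature tensor involves only the components $(dw,d\xi)$ and does not depend on $\ell$ or $L$, because this is true of the connection form and of the length of the orbits. The slices $\{\xi=\mathrm{const}\}$ of $W$ have the same properties.

With $p=(w,y)$ and a large constant $P$, define
$$\Psi(p)=e^{P|w|^2}-e^P+|y|^2,\qquad \Phi(p,\xi)=G(\xi)\,\Psi\big(p/G(\xi)\big)+\zeta(\xi).$$
Here $\zeta$ is smooth, vanishes on $J$, satisfies $0\leq\zeta''\leq K$, and has $\zeta''=K$ where $\dist(\xi,J)\geq d$. The parameters are chosen in the order $P,K,d,\ell,L$, with $d$ small and the others large.

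With $q=p/G$, the Euclidean Hessian of $\Phi$ is
$$D^2\Phi=G^{-1}D^2\Psi(q)\big[dp-qG'd\xi\big]^2+\big((\Psi(q)-q\cdot D\Psi(q))G''+\zeta''\big)d\xi^2 .$$
By convexity $\Psi(q)-q\cdot D\Psi(q)\leq\Psi(0)<0$, so $D^2\Phi$ is positive definite. For large $K$, the set $\{\Phi\leq0\}$ is a compact convex body with $r\leq1$ and $\xi$ in the interior of $\hat J$. Its boundary $M\subset W$ is diffeomorphic to $S^n$. Let $g_L$ be the induced metric.

Put $J'=\{\dist(\xi,J)\leq4d\}$. For $\xi\in J'$, the corresponding slice of $M$ is an $m$-sphere, and its metric $k_\xi$ does not depend on $L$. Let $\varrho(\xi)$ be the maximum of $r$ on this slice. Then $\varrho=G$ on $J$, and $\varrho-G\to0$ on $J'$ as $d\to0$. We fix $d$ so that $T_B(\varrho(\xi),\xi)>1/8-\gamma/2$ on $J'\setminus\bigcup J_j$.

\begin{lemme}\label{curv}
The metric $g_L$ has positive sectional curvature. Its curvature operator is at least $cL^{-4}$ where $\dist(\xi,J)\geq d$, with $c>0$ independent of $L$. The metrics $k_\xi$, $\xi\in J'$, have positive curvature operator.
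\end{lemme}

\begin{proof}
The Hessian of $\Phi$ in $W$ is $D^2\Phi+L^{-2}\xi\Phi_\xi\,d\alpha^2$, and $|d\alpha|\leq C|dw|$. For large $L$ it is positive definite, so $\sec>0$ by the Gauss equation.

Put $E=e^{Pr^2/G^2}$. On $\{d\xi=0\}$ we have
$$D^2\Phi\geq2E(P|dw|^2+P^2r^2dr^2)+2|dy|^2 .$$
For $K$ large it follows that, where $\zeta''=K$,
$$D^2\Phi\geq\tfrac32E(P|dw|^2+P^2r^2dr^2+P^2d\xi^2)+|dy|^2 .$$
For $\ell,L$ large we also have $|\nabla\Phi|\leq4E(Pr+1)$. Now $P/(Pr+1)\geq1/2$ and $(P+P^2r^2)/(Pr+1)\geq\sqrt P/2$. So in this region the second fundamental form satisfies
$$\II\geq B+cL^{-2}g_L,\qquad B=\tfrac1{16}\big(|dw|^2+\sqrt P(dr^2+d\xi^2)\big).$$
At $w=0$, $dr$ may be taken to be any unit covector on $\mathbb C^2$.

Work in the five-dimensional space of components $(dw,d\xi)$. Split a $2$-vector as $\omega_1+\omega_2$, where $\omega_1\in\Lambda^2\{dr=d\xi=0\}$ and $\omega_2\perp\Lambda^2\{dr=d\xi=0\}$. Since $\{dr=d\xi=0\}$ is three-dimensional, $\omega_1$ is decomposable, so $Rm_W(\omega_1,\omega_1)\geq0$. The quadratic form $Rm_W+\Lambda^2B$ is therefore at least
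$$-C|\omega_1||\omega_2|-C|\omega_2|^2+16^{-2}\big(|\omega_1|^2+\sqrt P|\omega_2|^2\big),$$
where $C$ depends only on $\hat J$. This is nonnegative for $P$ large. The Gauss equation gives $Rm=Rm_W+\Lambda^2\II\geq c^2L^{-4}$.

The same argument with $d\xi=0$, inside a slice of $W$, applies to $k_\xi$.
\end{proof}

\begin{lemme}\label{ext}
As $\ell\to\infty$, $T(k_\xi)\to T_B(\varrho(\xi),\xi)$ uniformly on $J'$.
\end{lemme}

\begin{proof}
If $n=4$ the two sides are equal, so let $n\geq5$. Where $r>0$, the slice is a family of Berger spheres whose parameter $r$ is a smooth function of $y$ independent of $\ell$. Around points with $r\to r_\infty>0$, the metrics $k_\xi$ thus converge to the product of $\mathbb R^{n-4}$ with the Berger sphere of parameters $(r_\infty,\xi)$.

Apply Lemma \ref{conv} at $y=0$. As the curvature blows up everywhere at time $T(k_\xi)$, we get $\liminf T(k_\xi)\geq T_B(\varrho,\xi)$.

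For the opposite inequality, fix a small $\eta>0$ and consider the growing domains
$$D_t=\{T_B(r,\xi)\leq t+\eta\},\qquad 0\leq t\leq T_B(\varrho,\xi)-\eta .$$
By Lemma \ref{conv}, $R\geq c/\eta$ on $\partial D_t$ at time $t$, for large $\ell$ and as long as the flow exists. At time $0$ we have $|\nabla\Phi|\leq4PEr+o(1)$ on the slice. So three principal curvatures are at least $c/(r+o(1))$, and $R\geq c/\eta$ on $D_0\subset\{r^2\leq8\eta\}$. By the minimum principle, $R\geq c/\eta$ on $D_t$. The last $D_t$ is the whole slice. Since $\Box R\geq2R^2/m$, it follows that $T(k_\xi)\leq T_B(\varrho,\xi)+C\eta$.
\end{proof}

Fix $\ell$ large. The number $\min_{J_j}T(k_\xi)$ depends continuously on $s_j$ and not on the other $s_i$. It is above $T_0$ for $s_j=0$ and below $T_0$ for $s_j=1$. We can thus choose the $s_j$ so that
\begin{equation}\label{dips}
\min_{J_j}T(k_\xi)=T_0\quad(1\leq j\leq N),\qquad T(k_\xi)\geq T_0+\gamma\ \text{ on }J'\setminus\textstyle\bigcup\operatorname{int}J_j .
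\end{equation}

\subsection{Appearance of stable spheres and of a neckpinch}

\begin{proof}[Proof of Theorem \ref{main} for $n\geq4$]
Item (1) is in Lemma \ref{curv}, and it implies (2). Let $T$ be the singular time of the flow starting at $g_L$. As $L\to\infty$, around points with $\xi\to\xi_\infty\in J'$, the metrics $g_L$ converge to $k_{\xi_\infty}+dz^2$. So Lemma \ref{conv} applies on $J'$.

We first control the two ends $\Omega=\{\dist(\xi,J)\geq2d\}$ for $t<\min(T,T_0+\gamma/2)$. By (\ref{dips}), the curvature is bounded independently of $L$ near $V=\{d\leq\dist(\xi,J)\leq3d\}$. The term $Q$ is locally Lipschitz and preserves nonnegativity of the curvature operator. Hence the least eigenvalue $\lambda$ of the curvature operator satisfies $\Box\lambda\geq-C|\lambda|$ on $V$, in the barrier sense. Apply Lemma \ref{local} to a fixed multiple of $e^{-Ct}(cL^{-4}e^{-Ct}-\lambda)$. On $\partial\Omega$ we obtain
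$$\lambda\geq c'L^{-4}-C'e^{-dL}>0 .$$
By Lemma \ref{cap}, the curvature stays bounded on $\Omega$.

Fix a small $\eta>0$ and put $s=T_0-\eta$. For large $L$, the above and Lemma \ref{conv} show that $T>s$, and that over $J$ the metric at time $s$ is close to the products $k_\xi(s)+dz^2$. The volume of $k_\xi(s)$ is $O(\eta^{m/2})$ at a minimum point of $T(k_\xi)$ in $J_j$. At the endpoints of $J_j$ it is bounded below independently of $\eta$. Lemma \ref{cmc} gives (3).

Let $U=\{\xi\in J:\ T(k_\xi)\leq T_0+3\eta\}$, viewed as a subset of $M$. For $\eta$ small and then $L$ large, $U$ consists of $\epsilon_1$-neck points at time $s$, and $\Theta/(T(k_\xi)-s)$ is as close to $1$ as we wish. So $\rho$ is close to $\eta$, and $\Theta$ is close to $4\eta$ on $\partial U$. Proposition \ref{criterion} applies and gives $T<T_0+2\eta$. The curvature stays bounded on $\Omega$, and by Lemma \ref{conv} also on the rest of $M\setminus U$. This proves (4).

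The argument applies to any sequence of metrics sufficiently $C^\infty$-close to the $g_L$. So for large $L$ the conclusions hold in a neighborhood of $g_L$.
\end{proof}

\section{Almost nonnegative curvature in dimension three}\label{three}

\subsection{Construction of the metrics}

Let $L$ be large. Constants in this section do not depend on $L$. Put
$$\delta=L^{-100},\qquad\theta=\delta^2,\qquad\omega=L^6,\qquad\xi=z/L .$$
Let $\sigma$ be the unit round metric on $S^2$. Let $dz^2+\psi_P(z)^2\sigma$ be the metric on $S^3$ obtained by closing the unit cylinder $|z|\leq4L$ with two copies of a fixed smooth cap, positively curved in its interior. Let $\chi$ be a fixed cutoff function, equal to $1$ on the cylinder and on a collar of each cap, and to $0$ near the poles.

Fix a smooth function $b(\xi)\in[0,5]$ that vanishes near $0$, equals $5$ for $|\xi|\geq1$, and has $N$ zeros separated by points where $b=5$. Put
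$$f=b^2-\xi^2,\qquad f_*=\min_{[-4,4]}f\in[-1,0],$$
$$\psi_0=\psi_P-\theta\chi^2\xi^2,\qquad\psi=\psi_P+\theta\chi^2f,\qquad\bar g=dz^2+\psi^2\sigma .$$
The metric $dz^2+\psi_0^2\sigma$ has $\sec\geq c\theta L^{-2}$ everywhere. The metric $\bar g$ is a very shallow dumbbell, with $\sec\geq c\theta L^{-2}$ on $\{|\xi|\geq1\}$.

Cover $S^2$ by finitely many isothermal charts, and take a partition of unity made of squares. Using the coordinate functions, we get functions $\phi_j$ and amplitudes $a_j$, supported in the charts, with
$$\sum_ja_j^2\,\frac{d\phi_j\otimes d\phi_j}{|d\phi_j|_\sigma^2}=\sigma,\qquad\text{and hence}\qquad\sum_ja_j^2=2 .$$
Multiplying the $\phi_j$ by constants, we arrange that $d\phi_i\pm d\phi_j\neq0$ on the common support of $a_i$ and $a_j$, for $i\neq j$. With $\beta=4b\chi\psi_P^{-1/2}$, define
$$v=\beta\sum_ja_j\cos(\omega\phi_j),\qquad g_0=\big(1+\delta v+\tfrac12\theta\beta^2\big)dz^2+\psi_0^2\sigma .$$
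From now on, $g$ is any metric within $\theta^2$ of $g_0$ in $C^4$.

\begin{lemme}\label{nostable}
For large $L$, the metric $g$ satisfies items (1) and (2) of Theorem \ref{main}.
\end{lemme}

\begin{proof}
The metric $g$ is within $C\delta\omega^2=CL^{-88}$ of the capped cylinder in $C^2$, and its diameter is $O(L)$. This gives $R\geq c$ and (1).

For $g_0$, the mean curvature of a level set of $z$ is a positive multiple of $\psi_0'$, whatever the coefficient of $dz^2$. So for $g$, the domains $\{z\geq a\}$ and $\{z\leq-a\}$ with $a\geq1$ are strictly mean convex. By the maximum principle, a closed connected minimal surface must meet $\{|z|\leq1\}$. If it is two-sided and stable, then its diameter is at most $C$, because $R\geq c$ \cite{SY}. It then lies in the region around $z=0$ where $b=0$. There $\Ric>0$, which contradicts stability.
\end{proof}

\subsection{Effect of the oscillations}

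Fix a small time $t_1>0$, independent of $L$, such that the flow $\bar g(t)$ has uniformly bounded geometry of all orders on $[0,t_1]$.

\begin{prop}\label{homog}
The flow starting at $g$ exists on $[0,t_1]$. Up to a diffeomorphism, $\|g(t_1)-\bar g(t_1)\|_{C^3}\leq C\theta L^{-3}$.
\end{prop}

\begin{proof}
Let $\bar g(t)+h(t)$ be the Ricci--DeTurck flow starting at $g$, with background $\bar g(t)$. Then
$$h(0)=\delta v\,dz^2-\theta q+O(\theta^2),\qquad q=\tfrac18\beta^2\psi^2\sigma-\tfrac12\beta^2dz^2 .$$
We have $\partial_th=\Delta_Lh+Q_2(h)+(\text{cubic terms})$, where $\Delta_L$ is the Lichnerowicz Laplacian and, by \cite[Lemma 2.1]{Sh},
\begin{align*}
Q_2(h)_{ij}={}&-h_{ab}\nabla_a\nabla_bh_{ij}+\tfrac12\nabla_ih_{ab}\nabla_jh_{ab}+\nabla_ah_{jb}\nabla_bh_{ia}-\nabla_ah_{jb}\nabla_ah_{ib}\\
&-\nabla_jh_{ab}\nabla_ah_{ib}-\nabla_ih_{ab}\nabla_ah_{jb}+Rm*h*h .
\end{align*}
Let $S(t,s)$ be the solution operator of $\partial_t-\Delta_L$, and put $h_1(s)=S(s,0)(v\,dz^2)$. Since $\|h(0)\|_{C^4}\leq C\delta\omega^4$, the Schauder estimates and Picard iteration in $C^{3,1/2}$ give existence, together with
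\begin{equation}\label{picard}
h(t_1)=\delta h_1(t_1)+\theta\Big(\int_0^{t_1}S(t_1,s)Q_2(h_1(s))\,ds-S(t_1,0)q\Big)+O(\delta^3\omega^{12})
\end{equation}
in $C^3$. The last term is $O(\theta L^{-28})$.

The operators $S(t,s)$ are bounded on each $C^k$. If $d\phi$ is bounded away from zero on the support of a tensor $X$, then integration by parts and the derivative bounds for the heat kernel give
\begin{equation}\label{osc}
\|S(t,s)(Xe^{i\omega\phi})\|_{C^k}\leq C_{j,k}\,(t-s)^{-(j+k)/2}\omega^{-j}\|X\|_{C^j}.
\end{equation}
So for $s\geq s_0=\omega^{-3/2}$, the tensor $h_1(s)$ is smaller than any power of $1/\omega$ in every $C^k$. In (\ref{picard}) we may thus drop $\delta h_1(t_1)$ and stop the integral at $s_0$.

Put $\kappa_j=|d\phi_j|^2_{\bar g(0)}$ and
$$V=\beta\sum_ja_je^{-\omega^2\kappa_js}\cos(\omega\phi_j).$$
Then $(\partial_s-\Delta_L)(V\,dz^2)=O(\omega^{k+1}e^{-c\omega^2s})$ in $C^k$. Hence $h_1-V\,dz^2=O(\omega^{k-1})$ in $C^k$. Differentiating $V$ in $z$ costs no power of $\omega$, so the formula for $Q_2$ gives
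$$Q_2(h_1)=\tfrac12\,\eta\otimes\eta-|\eta|^2dz^2+O(\omega),\qquad
\eta=\omega\beta\sum_ja_je^{-\omega^2\kappa_js}\sin(\omega\phi_j)\,d\phi_j,$$
in $C^0$. The error $O(\omega)$ contributes $O(\omega s_0)=O(\omega^{-1/2})$ to the integral.

Expand the products of sines. The terms with phases $2\phi_j$ and $\phi_i\pm\phi_j$ ($i\neq j$) contribute $O(\omega^{-1})$, by (\ref{osc}). What remains is
$$X(s)=\sum_j\tfrac12\omega^2\beta^2a_j^2e^{-2\omega^2\kappa_js}\big(\tfrac12d\phi_j\otimes d\phi_j-\kappa_jdz^2\big),\qquad\text{with}\quad\int_0^\infty X\,ds=q .$$
Finally $\|(S(t_1,s)-S(t_1,0))X\|_{C^3}\leq Cs\|X\|_{C^2}$, and this has integral $O(\omega^{-2})$. So the large parenthesis in (\ref{picard}) is $O(\omega^{-1/2})=O(L^{-3})$.
\end{proof}

\subsection{Pinching of a shallow dumbbell}

We now consider the family of metrics equal to $\bar g(t)$ for $t<t_1$ and to $g(t)$, pulled back as in Proposition \ref{homog}, for $t\geq t_1$. It is a Ricci flow apart from a jump of size $O(\theta L^{-3})$ in $C^3$. Each maximum principle below is applied twice, before and after $t_1$, on nested domains. The jump is smaller than every bound involved.

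Let $T$ be the singular time. The initial metrics have uniformly bounded curvature, are uniformly noncollapsed, and have $R\geq c$. Perelman's canonical neighborhood theorem \cite[12.1]{P}, \cite{KL} and Shi's estimates therefore give
\begin{equation}\label{deriv}
|\nabla^jRm|\leq C_jR^{1+j/2}\quad\text{on }S^3\times[0,T),\text{ for all }j\geq0 .
\end{equation}
Let $\lambda_1\geq\lambda_2\geq\lambda_3$ be the eigenvalues of $\mathcal M=Rg-2\Ric$. They are twice the principal sectional curvatures, and $\Box\mathcal M=\mathcal M^2+\mathcal M^\#$.

\begin{lemme}\label{grad}
Where $|\lambda_2|+|\lambda_3|\leq\epsilon'R$ and $\nabla\mathcal M\neq0$, we have $\Box|\nabla\mathcal M|\leq(2+C\epsilon')R\,|\nabla\mathcal M|$.
\end{lemme}

\begin{proof}
Commuting derivatives in moving frames gives
$$\Box\nabla_a\mathcal M=\nabla_a(\mathcal M^2+\mathcal M^\#)\pm2\sum_bR(e_a,e_b)\cdot\nabla_b\mathcal M,$$
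the sign depending on conventions. It suffices to bound the right side, as an operator on $\nabla\mathcal M$, at $\mathcal M=\operatorname{diag}(R,0,0)$. Split symmetric $2$-tensors into four parts: axial, mixed, tangential trace and tangential traceless. The first term multiplies them by $2R$, $R$, $R$, $-R$. The second term is $R$ times the infinitesimal rotation about the axis, applied to the tangential derivatives. It preserves the four parts and has norms $0$, $R$, $0$, $2R$ on them. Each sum is at most $2R$.
\end{proof}

Put $T_0=\frac12+\theta f_*$, $\tau=T_0-t$ and $t_*=T_0-\theta$.

\begin{lemme}\label{ode}
For large $L$, on $\{|\xi|\leq3\}$ and for $t\leq t_*$, $t<T$, we have
\begin{equation}\label{est}
\big|R^{-1}-(\tfrac12-t+\theta f)\big|\leq\theta L^{-1/2},\qquad|\lambda_2|+|\lambda_3|\leq L^{-1}R .
\end{equation}
\end{lemme}

\begin{proof}
For $t\leq t_*$ we have $\tau\leq\frac12-t+\theta f\leq C\tau$. Fix $\epsilon'$ so that $(2+C\epsilon')(1+\epsilon')\leq9/4$. Let $s_j$ be the time at which $\tau=(1-c_1)^jT_0$, truncated at $t_*$, where $c_1$ is a small constant. Let $V_j=\{|z|\leq4L-j\sqrt L\}$. We prove (\ref{est}) on $V_j\times[0,s_j]$ by induction on $j$. This suffices, since $O(\log L)$ steps reach $t_*$. At time $0$, (\ref{est}) holds on $V_0$; there the first error is $O(\theta L^{-2})$ and $|\nabla\mathcal M|\leq C\theta/L$.

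Assume (\ref{est}) on $V_j\times[0,s_j]$. By (\ref{deriv}) we have $|\partial_tRm|\leq CR^2$. For $c_1$ small it follows that
$$|\lambda_2|+|\lambda_3|\leq\epsilon'R,\qquad c\leq\tau R\leq1+\epsilon'\qquad\text{on }V_j\times[0,s_{j+1}].$$
By Lemma \ref{grad}, the function $\tau^{9/4}|\nabla\mathcal M|$ is a subsolution of the heat equation there. It is bounded by (\ref{deriv}), which also provides the curvature hypothesis of Lemma \ref{local}. That lemma and (\ref{distortion}) give, within distance $1$ of $V_{j+1}$,
$$\tau^{9/4}|\nabla\mathcal M|\leq C\theta/L+Ce^{-c\sqrt L}\leq C\theta/L .$$
Interpolating between this and (\ref{deriv}) at scale $\sqrt\tau$, we get on $V_{j+1}$
$$\tau^2|\nabla^2\mathcal M|\leq C\big(\theta L^{-1}\tau^{-3/4}\big)^{999/1000}\leq C\theta L^{-3/4}\tau^{-3/4}.$$

In an eigenframe of $\Ric$, the Ricci identity bounds each product $\sec(e_a,e_b)(\Ric_{aa}-\Ric_{bb})$ by $C|\nabla^2\mathcal M|$. Hence $|\lambda_2|+|\lambda_3|\leq C|\nabla^2\mathcal M|/R$. As $\tau\geq\theta$, this gives the second inequality in (\ref{est}). Also $\partial_tR=\Delta R+R^2+O\big(R(|\lambda_2|+|\lambda_3|)\big)$, so
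$$|\partial_tR^{-1}+1|\leq C\theta L^{-3/4}\tau^{-3/4}.$$
Integration from time $0$ gives the first inequality. Each step starts again from time $0$, so the constants do not depend on $j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} for $n=3$]
By Lemma \ref{nostable}, it remains to prove (3) and (4). Let $U=\{|\xi|\leq3\}$ and $V=\{1\leq|\xi|\leq3\}$.

Suppose first that $T>t_*$. By the canonical neighborhood theorem, the rescalings around points of $U$ at time $t_*$ subconverge to $\kappa$-solutions as $L\to\infty$. By (\ref{est}), these have a vanishing sectional curvature. Since $\mathbb RP^2$ does not embed in $S^3$, they are round cylinders. So for large $L$, $U$ consists of $\epsilon_1$-neck points, with
$$\Theta=R^{-1}=(1+f-f_*+o(1))\,\theta .$$
On $V$ we have $f\geq16$. Proposition \ref{criterion} applies, and gives $T\leq T_0+2\theta$ and $R\leq C/\theta$ on $V\times[t_*,T)$.

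Whether or not $T>t_*$, we conclude that $R\leq C/(S-t)$ on $V\times[0,T)$, where $S=T_0+3\theta$. By (\ref{deriv}), $|\nabla\log R|\leq C(S-t)^{-1/2}$ there. The evolution equation of $\mathcal M$ gives, in the barrier sense,
$$(\Box-2\nabla\log R\cdot\nabla)\frac{\lambda_3}R\geq\frac{\lambda_1^2(\lambda_2-\lambda_3)+\lambda_2^2(\lambda_1-\lambda_3)}{R^2}\geq0 .$$
Initially $\lambda_3/R\geq c\theta L^{-2}$ on $\{|\xi|\geq1\}$. Lemma \ref{local}, applied on $V$, shows that $\lambda_3/R\geq c\theta L^{-2}/2$ on $\{|\xi|=2\}$ for all $t<T$. By the maximum principle, $\lambda_3/R\geq c\theta L^{-2}/4$ on $\Omega=\{|\xi|\geq2\}$. Lemma \ref{cap}, applied from time $t_1$, shows that the curvature stays bounded on $\Omega$.

Together with Lemma \ref{ode}, this excludes $T\leq t_*$. Item (4) now follows from Proposition \ref{criterion}.

Finally, apply Lemma \ref{cmc} to $U$ at time $t_*$. By (\ref{distortion}), $\xi$ varies by $o(1)$ on each leaf, so the leaves have area $8\pi(1+f-f_*+o(1))\theta$. The factor $1+f-f_*$ is at most $2$ at the zeros of $b$, and at least $25$ at the points of $[-1,1]$ where $b=5$. We obtain $N$ disjoint stable minimal spheres, which proves (3).
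\end{proof}

\section{Type II singularities}\label{two}

We use an interpolation argument of the kind employed by Gu and Zhu \cite{GuZ}.

\begin{proof}[Proof of Theorem \ref{typeII}]
For $a\in[0,1]$, let $g^a$ be the metric $g_0$ with $\beta$ replaced by $a\beta$. The proof of Lemma \ref{nostable} applies to every $g^a$. The metric $g^0$ is positively curved, so it shrinks to a round point, while $g^1$ does not. Shrinking to a round point is an open condition, because it is equivalent to having $\Ric>0$ at some time. So there is a least $a_*>0$ for which it fails.

Suppose that the singularity of $g^{a_*}$ is of Type I. Every blow-up limit is then a $\kappa$-solution with $R\leq C/|t|$. By the classification of three-dimensional $\kappa$-solutions \cite{Br20,BDS}, it is a round sphere or a round cylinder. The sphere is excluded by the choice of $a_*$. So at some time $s$, all points with $R\geq\frac1{10}\max R$ are $\epsilon_1/2$-neck points.

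For $a<a_*$ close to $a_*$, the flow of $g^a$ at time $s$ then satisfies the hypotheses of Proposition \ref{criterion}, with $U=\{R\geq\frac13\max R\}$. It contains necks until its singular time, so it does not shrink to a round point. This contradicts the minimality of $a_*$.
\end{proof}

\end{document}
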